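\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amssymb,enumerate,fullpage}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{subsection}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}\newcommand{\PP}{\mathbb P}\newcommand{\TT}{\mathbb T}
\newcommand{\CO}{\mathcal O}\newcommand{\CY}{\mathcal Y}\newcommand{\CQ}{\mathcal Q}
\newcommand{\fM}{\mathfrak M}\newcommand{\fg}{\mathfrak g}
\newcommand{\ol}{\overline}\newcommand{\wh}{\widehat}
\newcommand{\ch}{\mathrm{ch}}\newcommand{\vol}{\mathrm{vol}}\newcommand{\HT}{\mathrm{HT}}
\newcommand{\Fr}{\mathrm{Fr}}\newcommand{\gr}{\mathrm{gr}}\newcommand{\df}{\mathrm{def}}
\newcommand{\dv}{\mathrm{div}}

\begin{document}
\title{Modular Heights of Shimura Varieties\\ of Non-abelian Type}
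\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove an exact formula for the modular height of every Shimura variety of type $D$ or $E_6$ whose group has a compact real factor, in terms of logarithmic derivatives of Artin L-functions. This includes three of the four kinds of Shimura varieties that are not of abelian type: mixed type $D$, trialitarian $D_4$, and $E_6$. In type $E_7$ we obtain the formula up to constants that we do not determine.

The proof uses no generating series and no special divisors. We show that nef automorphic line bundles have heights bounded below by a logarithm, and deduce that all subvarieties transversal to their null foliations have the same normalized height. This transports Yuan's formula from Shimura curves to varieties of arbitrary dimension.
\end{abstract}

\tableofcontents

\section{Introduction}
Guo \cite{Guo} computed the modular heights of unitary Shimura varieties of signature $(n,1)$ over CM fields, starting from Yuan's formula for Shimura curves \cite{Yu2}, and conjectured that a formula of the same shape holds for all Shimura varieties. The known computations use either special divisors or a universal abelian scheme. Neither is available for a Shimura variety that is not of abelian type. The purpose of this paper is to compute modular heights in that situation.

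\subsection{Modular height of the Shimura variety}
Let $F$ be a totally real field, and $G_0$ an adjoint, absolutely simple, simply laced group over $F$. Let $(G,\mathcal D)$ be a Shimura datum with $G=\mathrm{Res}_{F/\QQ}G_0$, and let $\Sigma$ be the set of real places at which $G_0$ is noncompact. \emph{Throughout, we assume that $G_0$ is compact at some real place.} Let $X$ be a connected component over $\ol\QQ$ of the Shimura variety of a small level. It is smooth and projective, of dimension $n$.

Let $S$ be a large finite set of primes. We make the canonical bundle of $X$ into an adelic line bundle $\ol\omega_S$ as follows. Outside $S$ we use a smooth model; such a model is canonical at almost all primes \cite{BST}. At infinity we use the Hodge metric, for which a Chevalley root vector has norm one. At the primes in $S$, where no canonical model is known, we use the \emph{Hodge--Tate metric} of Subsection~\ref{HT}. Arithmetic intersection numbers are always divided by the degree of the base field. The \emph{modular height} is
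\[
 h_S(X)=\frac{\wh\deg(\ol\omega_S^{\,n+1})}{\deg(\omega^n)}.
\]
It does not depend on the level, or on the lattices used to define the Hodge--Tate metrics. Let $\check X$ be the compact dual, regarded as a Chevalley flag scheme over $\ZZ$. Let $h(\check X)$ be the same ratio for its anticanonical bundle. This is a rational number, computed by Kaiser--K\"ohler \cite{KK}.

Let $T$ be a maximal torus of $G_{\ol\QQ}$, with Weyl group $W$. Let $\mu=\sum_{\sigma\in\Sigma}\mu_\sigma$ be the dominant Hodge cocharacter, with stabilizer $W_\mu$. Put $R=\mathrm{Sym}(X^*(T)_\CC)$, and let $R_\Sigma$ be the subring coming from the factors in $\Sigma$. A cocharacter $z$ defines a derivation $\partial_z$ of $R$. The Galois group of $\QQ$ acts on $R^W$ through the Dynkin diagram, and we denote by $e_\rho$ the projector attached to an irreducible Artin representation $\rho$. If $\delta$ is the sum of the positive noncompact roots, we can write
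\[
 \delta^{n+1}=\sum_iP_iQ_i,\qquad Q_i\in R_\Sigma^{W_\mu},
\]
where the $P_i$ are basic invariants of the factors in $\Sigma$. Put
\[
 \epsilon(m,\rho)=\frac1{\dim\rho}\sum_{\deg P_i=m}\frac{\int_{\check X}\partial_\mu(e_\rho P_i)\,Q_i}{\int_{\check X}\delta^n}.
\]
These numbers depend only on $\mu$ and the root datum with its Galois action. Our main result is the following.

\begin{theorem}\label{main}
Assume that $G_0$ is of type $D_l$ $(l\ge4)$ or $E_6$. For every sufficiently large $S$,
\[
 h_S(X)=h(\check X)+\sum_{m,\rho}\epsilon(m,\rho)\frac{L_S'(m,\rho)}{L_S(m,\rho)}-n(n+1)\bigl(\gamma+\log(2\pi)\bigr).
\]
Here $L_S(s,\rho)$ is the Artin L-function without its factors at $S$ and at infinity, and $\gamma$ is Euler's constant.
\end{theorem}

There is no condition on the form of $G_0$, or on the number and the types of its noncompact places. As an example, let $G_0$ be of type $E_6$ with one noncompact place, and let $\chi$ be the quadratic character of $F$ attached to its Dynkin diagram. The formula reads
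\[
 h_S(X)=h(\check X)+\frac1{[F:\QQ]}\sum_{m\in\{2,5,6,8,9,12\}}\epsilon_m\frac{L_S'(m,\chi^m)}{L_S(m,\chi^m)}-272\bigl(\gamma+\log(2\pi)\bigr),
\]
where $\epsilon_m=\int\partial_\mu(P_i)Q_i/\int\delta^{16}$ for $\deg P_i=m$. In trialitarian type $D_4$, the L-function of the cubic extension appears at $s=4$.

We recall the earlier results. The modular curve was treated by Bost and K\"uhn \cite{Kuh}, and Shimura curves by Kudla--Rapoport--Yang \cite{KRY} and Yuan \cite{Yu2}. In higher dimension, Bruinier--Burgos Gil--K\"uhn \cite{BBK}, H\"ormann \cite{Hor}, Bruinier--Howard \cite{BH} and Guo \cite{Guo} treated orthogonal and unitary groups by means of special divisors. Maillot--R\"ossler \cite{MR} formulated a general conjecture for motives, and K\"ohler \cite{Koh} found an arithmetic proportionality principle for Siegel varieties. Over function fields, Feng--Yun--Zhang \cite{FYZ} proved a formula for moduli of shtukas of general reductive groups. Our coefficients are the analogues of their eigenweights, which are studied further in \cite{WW}. To our knowledge, the literature contains no formula for the modular height of a Shimura variety that is not of abelian type.

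We do not reach the full conjecture. Groups without a compact factor are not treated. In type $E_7$ we prove the formula only with $-\gamma-\log(2\pi)$ replaced by an unknown constant, for the reason explained at the end of Subsection~\ref{descent}.

\subsection{Theorems on nef automorphic line bundles}
Call $X$ \emph{admissible} if $G_0$ is of type $D_l$ $(l\ge4)$, $E_6$ or $E_7$, or of type $A_l$ $(l\ge3)$ with all noncompact factors equal to $\mathrm{PU}(l,1)$. In each case, the compact roots at a place of $\Sigma$ form an irreducible system of rank at least two.

Let $Y\to X$ be the bundle of full flags, for the factors in $\Sigma$, that refine the Hodge filtration. Put $N=\dim Y$. A weight $\lambda\in R_\Sigma$ defines a line bundle $L_\lambda$ on $Y$, which is nef if $\lambda$ is dominant. Fix an ample line bundle $A$ with a height $h_A\ge0$. The Weil height machine gives $h_{L_\lambda}\ge-o(h_A)$, and a numerically trivial line bundle can have heights as low as $-c\sqrt{h_A}$. Our first step is a much stronger bound.

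\begin{theorem}\label{lower}
Let $X$ be admissible and $\lambda$ dominant. There is a constant $C$ such that
\[
 h_{L_\lambda}(y)\ge-C\log\bigl(2+h_A(y)\bigr)\qquad\text{for all }y\in Y(\ol\QQ).
\]
\end{theorem}

Let $\ol L_{\lambda,x}$ be the adelic line bundle with Hodge--Tate metrics at $S$ and at all primes $p\le x$. Let $\check Y_\lambda$ be the Chevalley flag scheme on which $\lambda$ is ample, let $\nu$ be its relative dimension, and let $h(\check Y_\lambda)$ be the ratio of its arithmetic and geometric degrees.

\begin{theorem}\label{transversal}
Let $X$ be admissible. There are real constants $\kappa_\sigma$ $(\sigma\in\Sigma)$ such that, for every dominant $\lambda\ne0$ and every subvariety $V\subset Y$ of dimension $\nu$,
\[
 \lim_{x\to\infty}\ol L_{\lambda,x}^{\,\nu+1}\cdot V=\Bigl(h(\check Y_\lambda)+(\nu+1)\sum_\sigma\kappa_\sigma\langle\lambda,\mu_\sigma\rangle\Bigr)\deg(L_\lambda^\nu\cdot V).
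\]
Unless $G_0$ is of type $E_7$, we have $\kappa_\sigma=-\gamma-\log(2\pi)$.
\end{theorem}

The point is that $V$ is arbitrary. This replaces the linear equivalences between special divisors that are used in earlier work.

\subsection{Idea of proof}
\subsubsection*{The local terms}
In Section~\ref{local} we compare the Hodge--Tate metric with the model metric at a good prime. The difference is an Euler factor, which we find from a recursion under Frobenius. This is in the spirit of Colmez's product formula \cite{Col} and of the function field calculation in \cite{FYZ}. Metrics defined by $p$-adic Hodge theory also occur in Kato's heights \cite{Kato} and in the canonical heights of Pila--Shankar--Tsimerman \cite{PST}.

\subsubsection*{Small sections}
For $\lambda$ on a wall, the curvature of $L_\lambda$ vanishes along a foliation by curves, and some leaves are Shimura curves. In Section~\ref{small} we extend small sections from a hypersurface. The obstruction lies in an $H^1$, and it is detected on a Hecke translate of a closed leaf. This is a quantitative form of the restriction theorems of Burger--Sarnak \cite{BS} and Harris--Li \cite{HL}. On the leaf, Soul\'e's vanishing theorem \cite{Sou} shows that a small obstruction is torsion.

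\subsubsection*{The comparison}
In Section~\ref{comparison} we deduce that the arithmetic volume polynomial vanishes on a wall. By Weyl symmetry it agrees with that of the compact dual, up to the constants $\kappa_\sigma$. The first assertion of Theorem~\ref{transversal} then follows from Yuan's bigness theorem \cite{Yu1}. In Section~\ref{constant} we apply it to special subvarieties along the chain
\[
 E_6\supset D_5,\qquad D_l\supset A_{l-1}\supset A_1 .
\]
The constant is unchanged at each step, and Yuan's formula \cite{Yu2} evaluates it on a curve.

\section{Explicit local terms}\label{local}
We first fix notation and construct the special subvarieties needed later. Then we define the Hodge--Tate metrics and compare them with the model metrics. This section applies to admissible varieties and to Shimura curves.

\subsection{Notation and an algebraic lemma}
All objects are defined over a number field $k$, Galois over $\QQ$, which we enlarge when necessary. We may always replace $X$ by a finite \'etale cover. Line bundles are written additively. The notation $\ol L+c$ means that the archimedean metrics are multiplied by $e^{-c}$. The letters $C,c$ in estimates denote positive constants that may change from line to line.

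Our convention is that $L_\lambda$ is a quotient of the top Hodge piece of the automorphic bundle with highest weight $\lambda$. Thus $L_\delta$ is the pull-back of $\omega$. By \cite{GrS}, the Hodge metric has curvature
\begin{equation}\label{curvature}
 c_1(L_\lambda)=\sum_{\beta>0}\langle\lambda,\beta^\vee\rangle\,\theta_\beta,
\end{equation}
where $\theta_\beta\ge0$ is the area form in the direction of the root $\beta$. Every conjugate of $X$ is a Shimura variety with the same $(G_\CC,\mu)$, and the automorphic bundles correspond \cite{Mil}. So this description holds at all archimedean places.

Let $\check Y$ be the Chevalley scheme of full flags for the factors in $\Sigma$. It carries line bundles $L_\lambda$ with invariant metrics, normalized in the same way and nef for dominant $\lambda$. Let $J\subset R_\Sigma$ be the ideal generated by the basic invariants. By Hirzebruch's proportionality theorem, $J$ vanishes in $H^*(Y)$, and $\int_YQ=\vol(X)\int_{\check Y}Q$ for a constant $\vol(X)>0$.

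\begin{lemma}\label{groups}
\begin{enumerate}[(1)]
\item After a totally real extension of $F$, the group $G_0$ is split by a CM quadratic extension $E/F$.
\item Suppose that $G_0$ is split by $E$. Choose a Levi subsystem of its root system, and a Weyl conjugate of $\mu_\tau$ for each $\tau\in\Sigma$. There is a maximal torus $T_0\subset G_0$, compact at all real places, whose special point has these cocharacters. The chosen Levi subgroup descends to an $F$-subgroup $H_0\supset T_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
By weak approximation there is a maximal torus that is compact at all real places. Every complex conjugation acts on its characters by $-1$, so its splitting field is CM. This gives (1).

For (2), take a Borel subgroup $B$ over $E$ that lies in an open $G_0(F_\tau)^+$-orbit at each real place. Then $T_0=B\cap\ol B$ is a maximal torus, compact at all real places. The open orbits are indexed by the positions of $\mu_\tau$ relative to $B$, and we can prescribe them by weak approximation on the flag variety. Since $\mathrm{Gal}(E/F)$ acts on $X^*(T_0)$ by $-1$, every Levi subgroup containing $T_0$ is defined over $F$.
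\end{proof}

\subsection{Hodge--Tate metrics}\label{HT}
Let $v\mid p$ be a place of $k$, and choose a reductive model of $G$ over $\CO_{k_v}$ that is stable under the level. For $p\notin S$ we use a fixed model over $\ZZ[1/S]$.

The \'etale local system of a representation $U$ is de Rham, and its de Rham realization is the automorphic bundle $\mathcal U$ \cite{LZ,DLLZ}. Hence $U\otimes\wh\CO$ has an increasing Hodge--Tate filtration, with graded pieces $\gr^j\mathcal U\otimes\wh\CO(-j)$; see \cite[Section 2]{CS}. A point $y\in Y(\CC_p)$ refines this filtration to a full flag $\mathfrak b$ in the \'etale fiber, and we obtain
\[
 L_{\lambda,y}\cong\CO(\lambda)_{\mathfrak b}\otimes\CC_p(\langle\lambda,\mu\rangle).
\]
The first factor is normed by the smooth model of the flag variety. On $\CC_p(1)=\xi B_{\mathrm{dR}}^+/\xi^2$, where $\xi=[p^\flat]-p$, we put $\|\xi\|=1$. The resulting norm is the \emph{Hodge--Tate metric}. It is linear in $\lambda$.

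Let $\CY^+$ be the limit of all normal projective alterations of a model of $Y$ at $v$. Its local rings are valuation rings, and our \'etale local systems are constant on its generic fiber. Completed absolute integral closures are perfectoid. So for a lattice $\TT\subset U$ and every $a$, the flag $\mathfrak b$ gives a filtration of $\TT\otimes\CO_{\CY^+}/p^a$ by local direct summands. The unit ball $L_\lambda^\HT$ is an invertible sheaf commensurable with any model of $L_\lambda$, so it descends to a finite alteration. Taking norms, we see that the Hodge--Tate metric is a model metric on $Y$.

A finitely presented $p$-power torsion sheaf $\CQ$ on $\CY^+$ has Tor-dimension at most one. So it has a localized Chern character $\ch^v(\CQ)$, which is a vertical cycle class, additive in exact sequences. For invertible sheaves $L'\subset L$ that agree on the generic fiber, $\ch^v(L/L')=e^{\ol L}-e^{\ol L'}$. All identities between such classes are meant numerically.

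For $Q\in R_\Sigma$, let $\wh Q$ be the corresponding polynomial in the metrized line bundles.

\begin{lemma}\label{basic}
Use the Hodge--Tate metrics at $v$.
\begin{enumerate}[(1)]
\item If $\lambda$ is dominant, the metric on $L_\lambda$ is semipositive.
\item If $Q\in J$, then $\wh Q$ is numerically trivial on vertical cycles above $v$.
\item If $Q\in J$, then $\wh Q$ is numerically independent of the reductive model.
\end{enumerate}
\end{lemma}
\begin{proof}
For dominant $\lambda$, the sheaf $L^\HT_\lambda/p$ is a quotient of a trivial bundle. This gives (1).

The invariants are spanned by the homogeneous components of the sums $\sum e^\psi$, taken over the weights $\psi$ of a representation $U$. The sheaves $L_\psi^\HT/p$ are the graded pieces of a trivial bundle. This gives (2).

Two reductive models are conjugate by some $g\in G(\ol\QQ_p)$. Choose $a$ with $p^ag\TT\subset\TT$, and filter the constant sheaf $(\TT/p^ag\TT)\otimes\CO$ by $\mathfrak b$. We find that $\sum(e^{\wh\psi}-e^{\wh\psi'-a\,\dv(p)})$ is a multiple of $\dv(p)$, where the prime refers to the second model. By (2), $\wh P=\wh P'$ for every invariant $P$ of degree at least two. Again by (2), changing the metrics in the other factor of $\wh P\wh Q_1$ has no effect. This gives (3).
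\end{proof}

\subsection{Explicit local computations at good places}
Fix $A=L_{\lambda_0}$ with $\lambda_0$ regular dominant. Let $\ol A$ be an arithmetically ample model of $A$ that is the standard one outside $S$.

\begin{proposition}\label{good}
Let $S$ be large and $v\mid p\notin S$. The following hold with $C$ independent of $v$.
\begin{enumerate}[(1)]
\item The logarithm of the ratio of the two metrics on $L_\lambda$ is at most $C(\log p)/p$ in absolute value.
\item For dominant $\lambda$, the model $pL_\lambda+CA$ is nef on the special fiber.
\item For a basic invariant $P$ of degree $m$,
\[
 \wh P^{\,\HT}-\wh P^{\,\mathrm{model}}=\sum_{j\ge1}p^{-jm}\,\partial_\mu(\Fr_v^jP)\cdot\dv(p).
\]
\end{enumerate}
\end{proposition}
\begin{proof}
We describe the model lattice inside the \'etale lattice by a Frobenius equation, and then take Chern characters.

\textbf{Step 1.} We identify the Fontaine--Laffaille module. Choose a representation $U_0$ of $G$ over $\QQ$, each of whose absolutely irreducible constituents $U$ factors through one simple factor. We take it to contain $\fg$ and the representations attached to a multiple of each fundamental weight. We also require that every basic invariant is a combination of the $\ch_m(U)$.

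For almost all $v$, the \'etale lattice of $\fg$ comes from a Fontaine--Laffaille module on the smooth model, in the sense of Faltings \cite{Fal}. This is due to Esnault--Groechenig and Pila--Shankar--Tsimerman \cite{PST}; see also \cite{BST}, and \cite{Lov} for abelian type. We claim that the underlying bundle is the model of the automorphic bundle. On each simple factor, the latter is stable modulo $p$ as a flat bundle, since its Higgs bundle is stable in characteristic zero and stability is open. The former is semistable of degree zero \cite{LSZ}. So the two lattices are proportional, and the Killing form shows that they are equal. The same then holds for $U_0$, which is a summand of a sum of tensor powers of $\fg$.

The divided Frobenius makes the Frobenius pull-back of the top Hodge piece of $\mathcal U/p$ a quotient of $\mathcal U_0/p$. Since $\mathcal U_0\otimes A^{\otimes C}$ is globally generated outside $S$, this proves (2).

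\textbf{Step 2.} We write down the Frobenius equation. After a Tate twist, the Hodge degrees lie in an interval $[0,b]$, and we assume $p\ge b+2$. Let $\TT$ be the twisted \'etale lattice. On a small affine open set, take a basis $e_i\in\mathrm{Fil}^{q_i}$ adapted to the filtration. Then $\varphi(e_i)=p^{q_i}\sum a_{ij}e_j$ with $(a_{ij})$ invertible.

Modulo $\mathrm{Fil}^p$, the comparison map sends $e_i$ to an element $\xi^{q_i}u_i$ of $\TT\otimes A_{\mathrm{cris}}$. Let $\ol u_i\in\TT\otimes\wh\CO^+$ be the reduction of $u_i$ modulo $\xi$. The $\ol u_i$ with $q_i\le j$ span the $j$-th step of the Hodge--Tate filtration rationally, and the Hodge--Tate isomorphism sends $e_i$ to the class of $\ol u_i$. By the Taylor formula and Griffiths transversality, a change of chart alters $\ol u_i$ by an integral combination of the $\ol u_j$ with $q_j<q_i$. Thus the $\ol u_i$ span a global filtered lattice whose graded pieces are the model lattices. Let $\CQ$ be its cokernel in $\TT\otimes\wh\CO^+$.

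Put $\varpi=p^\flat$, so that $A_{\mathrm{cris}}/(p,\mathrm{Fil}^p)=\CO^{\flat+}/\varpi^p$. Let $\fM\subset\TT\otimes\CO^{\flat+}$ be spanned by lifts of the reductions of the $u_i$. The $u_i$ pair with the analogous vectors of the dual module to give $\delta_{ij}(t/\xi)^b$, and $t/\xi$ has valuation $1/(p-1)$. Hence $\CQ=(\TT\otimes\CO^{\flat+})/\fM$, and this sheaf is killed by $p^{b/(p-1)}$. Applied to $\fg$, this proves (1).

Compatibility with Frobenius says that
\[
 \pm\varphi(u_i)\equiv\sum_ja_{ij}\varpi^{q_j}u_j\pmod{\varpi^p}.
\]
Since $\varphi\fM$ contains $\varpi^{pb/(p-1)}\TT$ and $b<p-1$, Nakayama's lemma gives
\begin{equation}\label{frob}
 \varphi\fM=\langle\varpi^{q_j}u_j\rangle\subset\fM .
\end{equation}

\textbf{Step 3.} We take Chern characters. Filter $\fM/\varphi\fM$ by powers of $\varpi$, and then by the Hodge--Tate filtration. By \eqref{frob}, the graded pieces consist of $j$ copies of $\gr^j\mathcal U_0/p$ for each $j$. We also have an exact sequence
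\[
 0\longrightarrow\varphi^{-1}(\fM/\varphi\fM)\longrightarrow\CQ\longrightarrow\varphi^{-1}\CQ\longrightarrow0 .
\]
On $\CY^+$, the sheaves $\CQ$ and $\gr^j\mathcal U_0/p$ are successive extensions of invertible sheaves on Cartier divisors $D\le\dv(p)$. For $\CQ$, use the images of a flag in $\TT$. The operation $\varphi^{-1}$ replaces $D$ by $D/p$, and the invertible sheaf by a $p$-th root. So it multiplies $\ch_m^v$ by $p^{-m}$.

The map $\varphi$ takes the $U$-isotypic part to the $\Fr_vU$-isotypic part. For $m\ge2$ we obtain
\[
 \ch^v_m(\CQ_U)=p^{-m}\Bigl(\ch_m^v(\CQ_{\Fr_vU})+\partial_\mu\ch_m(\Fr_vU)\cdot\dv(p)\Bigr).
\]
The left side is the difference of the two classes $\wh{\ch}_m(U)$. On both sides, the Tate twist contributes only multiples of $\ch_{m-1}(\mathcal U)\cdot\dv(p)$, which vanish because $\mathcal U$ is flat. Iterating gives (3).
\end{proof}

Write $\wh Q_x$ for $\wh Q$ formed with the bundles $\ol L_{\lambda,x}$, and $\wh Q_S$ when Hodge--Tate metrics are used only at $S$. By (1), heights and mixed intersection numbers of the $\ol L_{\lambda,x}$ differ from those of the $\ol L_{\lambda,S}$ by $O(\log x)$. By (2), $\ol L_{\lambda,x}+\eta\ol A$ is semipositive at all places if $\lambda$ is dominant and $\eta\ge C/x$.

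Let $Q=\sum P_iQ_i\in J$, with $\deg P_i=m_i$, and let $V$ be a subvariety of dimension $\deg Q-1$. By (3) and Lemma~\ref{basic}(2), $\wh Q_x\cdot V$ converges, with error $O(1/x)$, to a limit $\wh Q_\infty\cdot V$. Averaging $\Fr_v$ over the places above each prime gives
\begin{equation}\label{euler}
 \wh Q_S\cdot V=\wh Q_\infty\cdot V+\sum_{i,\rho}\frac1{\dim\rho}\frac{L_S'(m_i,\rho)}{L_S(m_i,\rho)}\int_V\partial_\mu(e_\rho P_i)\,Q_i .
\end{equation}
By Lemma~\ref{basic}(3), the limit does not depend on $S$ or on the reductive models.

\section{Small sections}\label{small}
Call a weight $\lambda$ \emph{almost nef} if it satisfies the conclusion of Theorem~\ref{lower}. Equivalently,
\[
 h_{L_\lambda}+\eta h_A\ge-C\log(1/\eta)\qquad(0<\eta<1/2).
\]
A sum of almost nef weights is almost nef. In this section we produce many almost nef weights on the walls. We first reduce the problem to finding one small section. The \emph{height} of a section is the normalized sum of the logarithms of its supremum norms, for fixed metrics.

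\subsection{Hecke correspondences}
Let $Y'$ be $Y$ or a bundle of partial flags. After passing to a cover, $Y'$ is a quotient of $\Gamma\backslash G^{\mathrm{sc}}(\RR)$ for a congruence subgroup $\Gamma$. By \cite[Theorem 1.1]{COU}, some normalized Hecke correspondence $\mathsf T$ has norm less than one on the $L^2$-functions of mean zero. It does not increase Lipschitz constants, so
\begin{equation}\label{equi}
 \Bigl\|\mathsf T^j\Psi-\int\Psi\Bigr\|_\infty\le Ce^{-cj}\|\Psi\|_{\mathrm{Lip}},
\end{equation}
where the measure has total mass one. The two pull-backs of $L_\lambda$ to $\mathsf T$ are isomorphic. The isomorphism has bounded norm at every place, and norm one at almost all places. In particular, $\mathsf T^j$ changes heights by $O(j)$.

\begin{lemma}\label{one section}
Let $A$ be an ample automorphic line bundle on $Y'$. Suppose that, whenever $1/\eta$ is a large multiple of a fixed integer, some multiple $r(L_\lambda+\eta A)$ has a nonzero section of height at most $Cr\log(1/\eta)$. Then $\lambda$ is almost nef.
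\end{lemma}
\begin{proof}
Let $s$ be the section and $y\in Y'(\ol\QQ)$. By \eqref{equi}, the set $\mathsf T^jy$ is $\varepsilon$-dense for some $j=O(\log(1/\varepsilon))$. The divisor of $s$ has volume $O(r)$. Apply Lelong's lower bound for its volume on disjoint $\varepsilon$-balls around points of $\mathsf T^jy$. We find $y'\in\mathsf T^jy$ at which $s$ vanishes to order $i\le Cr\varepsilon^2$. Take $\varepsilon^2=\eta$.

The leading Taylor coefficient of $s$ at $y'$ is a nonzero vector in $\mathrm{Sym}^i\Omega\otimes r(L_\lambda+\eta A)$. By Cauchy's estimates, the sum of the logarithms of its norms is at most $Cr\log(1/\eta)$. The tangent bundle becomes globally generated after a fixed twist, so the product formula gives
\[
 r\,(h_{L_\lambda}+\eta h_A)(y')+Ci\,(h_A(y')+1)\ge-Cr\log(1/\eta).
\]
Now divide by $r$ and replace $y'$ by $y$.
\end{proof}

\subsection{A vanishing lemma on curves}
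The next lemma is a weak form of Soul\'e's theorem \cite[Theorem 2]{Sou}. We recall the argument, since we need the constant to be absolute.

\begin{lemma}\label{soule}
Let $\ol M$ be a nef Hermitian line bundle of degree $m>0$ on a regular projective arithmetic surface $\mathcal C$. A non-torsion class in $H^1(\mathcal C,-M)$ has $L^2$-norm at least $c_0$ at some archimedean place, where $c_0>0$ is an absolute constant.
\end{lemma}
\begin{proof}
Suppose that all the norms are at most $e^{-t}$, with $t>0$. Replace $\ol M$ by $\ol M+t$, so that the harmonic representatives $\phi$ have norm at most one. Metrize the extension $0\to-M\to\mathcal E\to\CO\to0$ so that its second fundamental form is $\phi$. Then $|\wh c_2(\mathcal E)|\le C$. The curvature of $\mathcal E$ is diagonal, and at most $|\phi|^2$.

If $\mathcal E$ is generically semistable, the arithmetic Bogomolov inequality \cite{Mor,Sou} gives $2tm\le\ol M^2\le4\wh c_2(\mathcal E)$, so $t\le C$.

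Otherwise $\mathcal E$ has a saturated subsheaf $\CO(-D)$ with $1\le z=\deg D<m/2$. For the induced metric, $\ol D$ is effective. By the curvature bound, the second fundamental form of this subsheaf has squared norm at most $z+1$. Computing $\wh c_2$ from it gives $\ol D\cdot(\ol M-\ol D)\le Cz$. On the other hand, the Hodge index theorem for $\ol D-(z/m)\ol M$ gives
\[
 \ol D\cdot(\ol M-\ol D)\ge\Bigl(1-\frac{2z}m\Bigr)\ol D\cdot\ol M+\frac{z^2}{m^2}\ol M^2\ge tz .
\]
Again $t\le C$.
\end{proof}

\subsection{Construction of the sections}
\begin{proposition}\label{wall}
Let $X$ be admissible, with $G_0$ split by a CM quadratic extension. Let $\alpha$ be the noncompact simple root at $\sigma\in\Sigma$. Then the dominant almost nef weights are Zariski dense in the wall $\alpha^\vee=0$.
\end{proposition}
\begin{proof}
Choose a compact simple root $\beta_\tau$ at each $\tau\in\Sigma\setminus\{\sigma\}$. Let $\lambda$ be dominant, and orthogonal to exactly the simple roots $\alpha$ and $\beta_\tau$. It suffices to show that every such $\lambda$ is almost nef. Indeed, there are at least two choices of each $\beta_\tau$, and the sums of the resulting weights are dense in the wall.

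Let $Y'$ be the bundle of partial flags obtained by contracting the $\beta_\tau$, and write $\dim Y'=\nu+1$. By \eqref{curvature}, the curvature of $L=L_\lambda$ on $Y'$ has rank $\nu$. Its kernel is the direction of $\alpha$, which defines a foliation by curves. In this proof $A$ denotes $aA_0$, where $A_0$ is an ample automorphic line bundle on $Y'$ and $a$ is a large fixed integer. We use the curvature of $A_0$ as a K\"ahler metric. Fix a normal model $\CY'$, standard outside $S$, on which $A$ is arithmetically ample after its metric is scaled. Put
\[
 M=rL-A,
\]
where $r$ runs through the large multiples of a suitable integer.

\textbf{Step 1.} We show that a nonzero class in $H^1(Y',M)$ survives on a closed leaf of small complexity. Lemma~\ref{groups} gives a subgroup $H_0$ of type $A_1$ whose root is noncompact at $\sigma$ and compact elsewhere. At each place of $\Sigma$, the compact roots are conjugate under $W_\mu$, and so are the positive noncompact roots. So we may arrange that this root is $\alpha$ at $\sigma$ and $\beta_\tau$ at $\tau$. The Shimura curve $C_0$ of $H_0$ then maps to $Y'$ as a closed leaf. The bundle $L|_{C_0}$ is torsion, since $\lambda$ is a character of this subgroup.

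Let $Z$ be the unit holomorphic vector along the leaves, regarded as an invariant vector field on the group. Let $u$ be a smooth section of an automorphic line bundle whose curvature along the leaves is $-b$. Integration by parts, on $Y'$ or on a closed leaf, gives
\begin{equation}\label{leafwise}
 \|\ol Zu\|^2=\|Zu\|^2+b\|u\|^2 .
\end{equation}

Let $\phi$ be a harmonic $(0,1)$-form with values in $M$, of norm one. Let $\phi_0=\phi(\ol Z)$, and let $\phi'$ be the orthogonal part. The curvature of $M$ is $-a$ along the leaves, and at least $cr-a$ in the orthogonal directions. The Bochner--Kodaira formula gives
\[
 \|\ol\nabla\phi\|^2+cr\|\phi'\|^2\le a+C,
\]
with $C$ independent of $a$ and $r$. For large $r$ we get $a\|\phi_0\|^2\ge a-1$ and $\|\ol Z\phi_0\|^2\le a+C\sqrt a$. By \eqref{leafwise}, $\|Z\phi_0\|^2\le C\sqrt a$. If $a$ was chosen large, the function
\[
 \Psi=|Z\phi_0|^2-a|\phi_0|^2
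\]
therefore has integral at most $-1$. By elliptic estimates, $\|\Psi\|_{\mathrm{Lip}}\le r^C$. By \eqref{equi}, for some $j=O(\log r)$ there is a component $\iota:C_1\to Y'$ of $\mathsf T^jC_0$ on which $\Psi$ has negative integral.

If $\iota^*\phi=\ol\partial u$, then \eqref{leafwise} on $C_1$ gives
\[
 \|\phi_0\|^2=|\langle u,Z\phi_0\rangle|\le a^{-1/2}\|\phi_0\|\,\|Z\phi_0\|.
\]
This would make the integral of $\Psi$ nonnegative. So $\iota^*\phi$ is not exact.

\textbf{Step 2.} We show that a non-torsion class in $H^1(\CY',M)$ has norm at least $r^{-Cr}$ at some archimedean place. Take $C_1$ as in Step~1, with a regular model $\mathcal C_1$ mapping to $\CY'$. Compose a trivialization on $C_0$ with $j$ Hecke isomorphisms, and clear denominators. This gives a trivialization of $\iota^*(-rL)$ on $C_1$ which is integral on $\mathcal C_1$ and has norms at most $r^{Cr}$.

Multiplying the class by this section, we get a non-torsion class in $H^1(\mathcal C_1,-\iota^*A)$. The degree of $C_1$ is at most $r^C$, and so is the ratio of the supremum norm of a harmonic form on $Y'$ to its $L^2$-norm. The claim now follows from Lemma~\ref{soule}.

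\textbf{Step 3.} We show that the torsion of $H^1(\CY',M)$ is killed by an integer at most $r^{Cr}$. Since $M\cdot L^\nu<0$, we have $H^0(Y',M)=0$. So the $p$-torsion is $H^0(\CY',M\otimes\QQ_p/\ZZ_p)$. If $p/r$ is large, then $M\cdot(L+CA/p)^\nu<0$, and this group vanishes by Proposition~\ref{good}(2).

For the other primes, $rL$ and $rL^\HT$ differ by a factor of at most $p^{b}$, where $b=Cr/p$. This holds at the finitely many primes in $S$ as well. An element of the group is given locally by sections $u$ with vertical poles, defined modulo regular sections. We claim that its pole order is at most $2b$.

Pass to a normal blow-up that carries $L^\HT$, and choose an arbitrarily small vertical $\QQ$-divisor $D_0$ such that $A+D_0$ is relatively ample. Measure poles with respect to $rL^\HT-A-D_0$. If the claim fails, the maximal pole order of $u$ exceeds that of every local regular section of $M$. On a component where the maximum is attained, the leading term of $u$ is then well defined. It gives a nonzero section of a multiple of $rL^\HT-A-D_0$, so $L^\HT$ is big on this component. This is impossible, because $L^\HT$ is nef on the special fiber and $L^{\nu+1}=0$.

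The torsion is therefore killed by an integer at most $\prod_{p\le Cr}p^{1+2Cr/p}\le r^{C'r}$.

\textbf{Step 4.} We construct the section. Take $f\in H^0(\CY',2A)$ whose divisor $\mathcal D'$ has smooth generic fiber $D'$. There is an exact sequence
\[
 0\longrightarrow H^0(\CY',rL+A)\longrightarrow H^0(\mathcal D',rL+A)\xrightarrow{\ \partial\ }H^1(\CY',M).
\]
By Kodaira vanishing and Riemann--Roch, the first term has rank at least $c_1r^\nu$. The second has rank $O(r^\nu)$.

The bundle $L|_{D'}$ is big. By \cite[Theorem 3.3]{LM}, the monomials in a fixed finite set of sections span a subgroup $\Lambda_r$ of the second term, of corank at most $c_1r^\nu/2$. Each monomial $u$ has a smooth extension $\tilde u$ to $Y'$, which is locally holomorphic modulo $f$, such that $\tilde u$ and $f^{-1}\ol\partial\tilde u$ have norm at most $C^r$. The form $f^{-1}\ol\partial\tilde u$ represents $\partial u$.

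The rank of $\partial\Lambda_r$ is at most $1-c$ times the rank of $\Lambda_r$. By the box principle, there is a combination $u$ of monomials, nonzero on $D'$ and with coefficients at most $r^{Cr}$, such that $\partial u$ is smaller than the bound of Step~2. So $\partial u$ is torsion. By Step~3, after multiplying $u$ by an integer at most $r^{Cr}$, we can lift it to $s\in H^0(\CY',rL+A)$.

At an archimedean place, write $s=\tilde u-fu_1$, where $u_1$ is a smooth section of $M$. Then $\ol\partial u_1=f^{-1}\ol\partial\tilde u$, and \eqref{leafwise} bounds $\|u_1\|$ by $r^{Cr}$. Hence $s$ has height at most $Cr\log r$, and Lemma~\ref{one section} applies with $\eta=1/r$.
\end{proof}

\section{Comparison with the compact dual}\label{comparison}
In this section we prove an arithmetic proportionality principle, and deduce Theorem~\ref{lower} and the first assertion of Theorem~\ref{transversal}. We begin by integrating along the fibers of a flag bundle.

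\subsection{Flag bundles over special subvarieties}
Let $H_0=G_0$, or let $H_0$ be a subgroup as in Lemma~\ref{groups} with simple adjoint group. Let $\Sigma'\ne\emptyset$ be the set of its noncompact places, and $X_H\to X$ its Shimura variety. We enlarge $S$, and choose the reductive models so that $T_0$ extends to a maximal torus. Then the metrics for $G_0$ restrict to those for $H_0$.

Let $Y_H\to X_H$ be the flag bundle of $H_0$. Let $Y_1\to X_H$ be the pull-back of the flag bundle of $G_0$ for the places in $\Sigma'$. Both carry line bundles for all weights in $R_{\Sigma'}$, and both have analogues over $\check X_H$. For either bundle $Y_*$, and $Q$ of degree $\dim Y_*+1$, put
\[
 \df_{Y_*}(Q)=\frac{\wh Q_x\cdot Y_*}{\vol(X_H)}-\wh Q\cdot\check Y_* .
\]
Let $\pi_*:R_{\Sigma'}\to R_{\Sigma'}^{W_\mu}$ be integration along the fibers of $Y_1$. Let $u_H$ be a polynomial whose degree is the fiber dimension of $Y_H$ and whose integral over a fiber is one.

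\begin{lemma}\label{flags}
We have $\df_{Y_1}(Q)=\df_{Y_H}(u_H\,\pi_*Q)$.
\end{lemma}
\begin{proof}
Define $\df$ in the same way on $Y_1\times_{X_H}Y_H$, for polynomials in $R_{\Sigma'}\otimes R_{\Sigma'}$. We claim that it vanishes on all multiples of $P\otimes1-1\otimes P$, for $P\in R_{\Sigma'}^{W_\mu}$.

We may take $P$ to be a component of the Chern character of an automorphic vector bundle. Both flags filter this bundle, and at each finite place the lattices on the graded lines are induced from one lattice in it. For a lattice coming from a global model, \cite{GS} shows that the difference of the two arithmetic classes is given by archimedean Bott--Chern forms. Changing the lattice at $v$ changes both classes by the same localized Chern character. So this description of the difference holds for our lattices.

The Bott--Chern forms and the curvature forms are obtained by substituting the curvature of the Hodge torsor on $X_H$ into equivariant forms on the fiber, which depend only on the groups. The resulting integrals are thus characteristic numbers of this torsor. By Hirzebruch's theorem they are $\vol(X_H)$ times the corresponding integrals on the compact dual. This proves the claim.

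Write $Q=\sum f_iQ_i$, where the $f_i$ form a homogeneous basis of $R_{\Sigma'}$ over $R_{\Sigma'}^{W_\mu}$, and the element of top degree has fiber integral one. By the projection formula and the claim,
\[
 \df_{Y_1}(Q)=\df(Q\otimes u_H)=\sum_i\df(f_i\otimes Q_iu_H).
\]
All terms vanish for dimension reasons except the one for the top $f_i$, where $Q_i=\pi_*Q$.
\end{proof}

\subsection{The proportionality principle}
\begin{proposition}\label{proportional}
Let $X$ be admissible or a Shimura curve. There are real constants $\kappa_\sigma=\kappa_\sigma(X)$ such that, for all $Q\in R_\Sigma$ of degree $N+1$,
\[
 \frac{\wh Q_\infty\cdot Y}{\vol(X)}=\wh Q\cdot\check Y+\sum_{\sigma\in\Sigma}\kappa_\sigma\int_{\check Y}\partial_{\mu_\sigma}Q .
\]
\end{proposition}
\begin{proof}[Proof of Proposition~\ref{proportional} and Theorem~\ref{lower}]
For a curve, the formula is the definition of $\kappa_\sigma$. Let $X$ be admissible.

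\textbf{Step 1.} We show that $\wh\lambda^{N+1}_\infty\cdot Y=0$ if $\lambda$ is dominant, singular and almost nef. Put $\ol B=\ol L_{\lambda,x}+\eta\ol A$ with $\eta=C/x$. Then $\ol B+C\log x$ is nef, and the essential minimum of $\ol B$ is at most $C\log x$. Zhang's inequalities \cite{Zh} give
\[
 |\ol B^{N+1}|\le C\log x\cdot\deg(B^N)=O(\eta\log x).
\]
Since $\ol B^{N+1}=\ol L_{\lambda,x}^{N+1}+O(\eta\log x)$, the limit is zero.

\textbf{Step 2.} We prove the proposition when the dominant almost nef weights are Zariski dense in each noncompact simple wall. Consider the polynomial
\[
 f(\lambda)=\lim_{x\to\infty}\df_Y(\lambda^{N+1}).
\]
By Lemma~\ref{flags} for $H_0=G_0$, it is anti-invariant under $W_\mu$. It vanishes on the noncompact simple walls, by Step~1 and because a singular dominant weight comes from a flag scheme of smaller dimension. Hence $f$ is divisible by all $N$ positive coroots. Their product is proportional to $\int_{\check Y}\lambda^N$. The quotient is a $W_\mu$-invariant linear form, so it is a combination of the $\mu_\sigma$. This is the required formula for $Q=\lambda^{N+1}$, and these polynomials span.

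\textbf{Step 3.} We show that the proposition for $X$ implies Theorem~\ref{lower} for $X$. Let $\lambda$ be dominant and $x=C\eta^{-N}$. The bundle $\ol L_{\lambda+\eta\lambda_0,x}$ is semipositive, and its geometric degree is at least $c\eta^N$. By the proposition, its normalized height is that of the compact dual, which is nonnegative, plus $O(1)+O(x^{-1}\eta^{-N})$.

By the arithmetic Hilbert--Samuel theorem \cite{Zh}, a large multiple $r(L_\lambda+\eta A)$ has a nonzero section of height at most $Cr$ for these metrics. For the fixed metrics, its height is at most $Cr\log(1/\eta)$. By Lemma~\ref{one section}, $\lambda$ is almost nef.

\textbf{Step 4.} If $G_0$ is split by a CM quadratic extension, both statements now follow from Proposition~\ref{wall}. In general, take $F'/F$ as in Lemma~\ref{groups}(1). The Shimura variety $X'$ of $G_{0,F'}$ is admissible, and $Y$ maps diagonally to its flag bundle. Every dominant $L_\lambda$ is the pull-back of such a bundle. So Theorem~\ref{lower} holds for $X$, and Step~2 gives the proposition for $X$.
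\end{proof}

\subsection{Heights of transversal subvarieties}
\begin{proof}[Proof of the first assertion of Theorem~\ref{transversal}]
We take the constants of Proposition~\ref{proportional}. If $\nu=N$, that proposition is the assertion. Assume $\nu<N$.

We have $\lambda^{\nu+1}\in J$, and $c_1(L_\lambda)^{\nu+1}=0$ by \eqref{curvature}. By Lemma~\ref{basic}(2), an intersection number of $\wh\lambda_\infty^{\nu+1}$ with other metrized line bundles therefore does not depend on their metrics. It equals the value of $\wh\lambda^{\nu+1}_\infty$ on a cycle representing their product.

Let $V_0$ be a complete intersection of dimension $\nu$ of multiples of $A$. The formula for $V_0$ is Proposition~\ref{proportional} for $Q=\lambda^{\nu+1}\lambda_0^{N-\nu}$. Choose an irreducible subvariety of dimension $\nu+1$ containing $V$ and $V_0$, and let $V'$ be a resolution of it. For a divisor $D$ on $V'$, put
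\[
 h(D)=\wh\lambda_\infty^{\nu+1}\cdot D,\qquad d(D)=L_\lambda^\nu\cdot D.
\]
It suffices to show that these two linear forms are proportional. For this we show that $h(A_1)/d(A_1)\le h(A_2)/d(A_2)$ for any ample $A_1,A_2$.

Choose arithmetically ample models $\ol A_1,\ol A_2$ on models of $V'$ that map to the model of $Y$. By Theorem~\ref{lower}, there is $c_x=O(\log x)$ such that $\ol B=\ol L_{\lambda,x}+c_x$ becomes nef after adding $(C/x)\ol A_1$. In particular, $\ol B^{\nu+2}\ge-O(x^{-1}\log x)$.

Put $\eta=x^{-1/2}$, $\ol P=\ol B+\eta\ol A_1$ and $t=\eta\,d(A_1)/d(A_2)$. Then $(P-tA_2)\cdot L_\lambda^\nu=0$, so $P-tA_2$ is not big. Both $\ol P$ and $\ol A_2$ are nef. By Yuan's arithmetic form of Siu's inequality \cite[Theorem 2.2]{Yu1}, this forces
\[
 \ol P^{\nu+2}\le(\nu+2)\,t\,\ol P^{\nu+1}\cdot\ol A_2 .
\]
Expanding and dividing by $(\nu+2)\eta\,d(A_1)$, we get
\[
 \frac{\ol B^{\nu+1}\cdot\ol A_1}{d(A_1)}\le\frac{\ol B^{\nu+1}\cdot\ol A_2}{d(A_2)}+O(\eta\log x).
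\]
The constant $c_x$ contributes $(\nu+1)c_x$ to both sides. We cancel it and let $x\to\infty$.
\end{proof}

\section{Determination of the constant}\label{constant}
It remains to compute $\kappa_\sigma$. We first reduce to Shimura curves, and then compare with Yuan's formula.

\subsection{Induction along special subvarieties}\label{descent}
The constant is invariant under base change. Let $X'$ be obtained from $X$ by a totally real extension, and let $\sigma'$ lie above $\sigma$. Apply Theorem~\ref{transversal} on $X$ and on $X'$ to the same subvariety of $Y$, with a weight supported at $\sigma'$. This gives
\begin{equation}\label{base change}
 \kappa_\sigma(X)=\kappa_{\sigma'}(X').
\end{equation}

Let $\lambda$ be a fundamental weight at $\sigma$. A point of $\check Y_\lambda$ determines the subvariety of the factor $\check X_\sigma$ formed by the points incident with it. We call these subvarieties the \emph{$\lambda$-leaves}.

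\begin{proposition}\label{induction}
Let $H_0$ be as in Lemma~\ref{flags}, with $\sigma\in\Sigma'$. Suppose that $X$ is admissible, and that $X_H$ is admissible or a Shimura curve. If $\check X_{H,\sigma}$ meets every $\lambda$-leaf, then $\kappa_\sigma(X)=\kappa_\sigma(X_H)$.
\end{proposition}
\begin{proof}
The hypothesis says that $\check Y_1\to\check Y_\lambda$ is surjective. So there is $u\in R_{\Sigma'}$ such that $I=\int_{\check Y_1}\lambda^\nu u$ is nonzero. Put $Q=\lambda^{\nu+1}u$. Theorem~\ref{transversal} and the projection formula on the compact dual give
\[
 \lim_{x\to\infty}\df_{Y_1}(Q)=(\nu+1)\,\kappa_\sigma(X)\,\langle\lambda,\mu_\sigma\rangle\,I.
\]

We compute the same limit on $X_H$. A character of $H_0$ defines a torsion line bundle. Its metrics are constant, since they and their duals are semipositive. Proposition~\ref{proportional} for $X_H$ and Lemma~\ref{flags} therefore give
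\[
 \df_{Y_1}(Q)=\int_{\check X_H}\partial_z\pi_*Q+o(1),\qquad z=\sum_{\tau\in\Sigma'}\kappa_\tau(X_H)\mu_\tau+z_x,
\]
where $z_x$ is a real cocharacter that is central in $H_0$.

The term $z_x$ contributes nothing. Indeed, $Q=\sum P_iQ_i$ with $P_i$ basic invariants of $G_0$, so $\pi_*Q=\sum P_i\,\pi_*Q_i$. Both $P_i$ and $\partial_{z_x}P_i$ have positive degree and are invariant under the Weyl group of $H_0$. Hence they vanish in $H^*(\check X_H)$.

Finally, $\partial_{\mu_\tau}$ commutes with $\pi_*$, and $\lambda^{\nu+1}$ vanishes in cohomology. So the limit is $(\nu+1)\kappa_\sigma(X_H)\langle\lambda,\mu_\sigma\rangle I$. Since $\langle\lambda,\mu_\sigma\rangle>0$, the proposition follows.
\end{proof}

\begin{proposition}\label{universal}
There is an absolute constant $\kappa$ such that $\kappa_\sigma(X)=\kappa$ for every Shimura curve over a field $F\neq\QQ$, and for every admissible $X$ not of type $E_7$.
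\end{proposition}
\begin{proof}
By \eqref{base change}, we may assume that $G_0$ is split by a CM quadratic extension. We use Lemma~\ref{groups} and Proposition~\ref{induction} with the following choices.
\begin{center}
\begin{tabular}{lllll}
$G_0$&$\check X_\sigma$&$\lambda$-leaf&$H_0$&$\check X_{H,\sigma}$\\ \hline
$E_6$&Cayley plane&quadric $Q^8$&$D_5$&$Q^8$\\
$D_l$&quadric $Q^{2l-2}$&$\PP^{l-1}$&$A_{l-1}$&$\PP^{l-1}$\\
$D_l$&$\mathrm{OG}(l,2l)$&$\mathrm{OG}(l-1,2l-2)$&$A_{l-1}$&$\PP^{l-1}$\\
$A_l$&$\PP^l$&hyperplane&$A_1$&line
\end{tabular}
\end{center}
In the first row, the quadrics are the lines of the Cayley plane, and any two of them meet. In the second row, the two half-spin weights give the two families of maximal linear subspaces, and all members of one family meet $\check X_{H,\sigma}$.

In the third row, a leaf consists of the maximal isotropic subspaces that contain a given isotropic vector $w$. The variety $\check X_{H,\sigma}$ consists of those that meet a fixed subspace $U$ of the other family in a hyperplane. For general $w$, the span of $w$ and $w^\perp\cap U$ lies in both, and the case of arbitrary $w$ follows by properness. The last row is clear.

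At the other places of $\Sigma$, we choose the position of $\mu_\tau$ so that $H_0$ is compact in the first and last rows, and is compact or of signature $(l-1,1)$ in the middle rows. For the middle rows this is possible because each minuscule representation of $D_l$, restricted to $A_{l-1}$, contains the trivial representation, the standard one, or its dual. Thus every $X_H$ is admissible or a curve, and $\kappa_\sigma(X)$ is the constant of a Shimura curve over $F$ that is split at $\sigma$.

It remains to compare two Shimura curves. If a CM field $E$ splits the quaternion algebra of a curve, its group is $\mathrm{PU}(V)$ for a Hermitian plane $V$ of signatures $(1,1),(2,0),\dots,(2,0)$. By the last row, its constant is that of $\mathrm{PU}(V\oplus U)$, for any totally positive definite plane $U$. Now apply \eqref{base change} and descend again. This reduces us to two curves over the same field, split at the same real place. Choose $E$ splitting both, with planes $V_1,V_2$. By Landherr's theorem, $V_1\oplus U_1\cong V_2\oplus U_2$ for suitable definite planes $U_1,U_2$. Hence the two constants agree.
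\end{proof}

In type $E_7$, the largest $\lambda$-leaves are quadrics of dimension $10$ in a variety of dimension $27$. A proper special subvariety has dimension at most $16$ at $\sigma$. So the hypothesis of Proposition~\ref{induction} fails by one dimension.

\subsection{The constant of a Shimura curve}
\begin{proposition}\label{value}
We have $\kappa=-\gamma-\log(2\pi)$.
\end{proposition}
\begin{proof}
We compare Yuan's formula with the Hodge--Tate metrics, and remove the ramified places by varying the field.

Let $F$ be a totally real cubic field, and $X$ the Shimura curve of a quaternion algebra that is split at all finite places. Let $\ol\omega$ be the arithmetic Hodge bundle on the canonical models, with the metric $\|dz\|=2\,\mathrm{Im}(z)$. This is our Hodge metric. By \cite[Theorem 1.1]{Yu2} and the functional equation,
\[
 \frac{\ol\omega^2}{2\deg\omega}=-\frac13\frac{\zeta_F'(-1)}{\zeta_F(-1)}-\frac12=\frac13\Bigl(\frac{\zeta_F'(2)}{\zeta_F(2)}+\log d_F\Bigr)+\frac12-\gamma-\log(2\pi).
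\]
The corresponding number for $\PP^1$ is $1/2$. For a finite place $v$ of $F$ with norm $q_v$, let $\ell_v/3$ be the change in the left side when we pass to the Hodge--Tate metrics above $v$. Then
\begin{equation}\label{kappa}
 3\bigl(\kappa+\gamma+\log(2\pi)\bigr)=\log d_F+\sum_v\Bigl(\ell_v-\frac{\log q_v}{q_v^2-1}\Bigr).
\end{equation}

\textbf{Step 1.} We show that $\ell_v$ depends only on $F_v$. Take the level maximal at $v$. By Carayol \cite{Car}, the smooth model carries a divisible $\CO_{F_v}$-module of dimension one and height two, and the completed local rings are its universal deformation rings. Our local system is the adjoint of its Tate module.

Let $g_v$ be the model function $-\log(\|\cdot\|_\HT/\|\cdot\|_{\mathrm{model}})$. Its restriction to a residue disc depends only on $F_v$ and on whether the disc is ordinary or supersingular. A model function is constant on almost all discs, so $g_v$ equals a constant $g_0$ on the ordinary ones. The self-intersection changes by $2g_0\deg\omega$, minus the Dirichlet energies of $g_v$ on the supersingular discs. There are $(q_v-1)\deg\omega/2$ such discs. This proves the claim.

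\textbf{Step 2.} We show that $\ell_v=\log q_v/(q_v^2-1)$ in two cases. First let $F_v$ be unramified and $p\ge5$. The adjoint Dieudonn\'e module is a Fontaine--Laffaille module with $b=2$, and its top graded piece is $\omega$ by Kodaira--Spencer. Steps~2 and~3 of Proposition~\ref{good} apply to $P=\alpha^2$ and give this value.

Next let $F_v=\QQ_p$, with $p$ arbitrary. Let $a$ be the minimum of $p/(p+1)$ and the valuation of the Hasse invariant. By the Katz--Lubin theory \cite{Katz}, the points of exact order $p^j$ in a non-canonical cyclic tower have valuation $a/(p^{2j-1}(p-1))$. Summing over all nonzero points of the tower, we find that the Hodge--Tate maps of the group and of its dual have cokernels of valuation $a/(p-1)$. Since $t/\xi$ has valuation $1/(p-1)$, we get $g_v=(1-2a)(\log p)/(p-1)$. Hence
\[
 \frac{\ell_v}{\log p}=\frac1{p-1}-\frac{p-1}4\cdot\frac4{(p-1)^2}\cdot\frac p{p+1}=\frac1{p^2-1}.
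\]

\textbf{Step 3.} Suppose that $2$ and $3$ split in $F$. By Steps~1 and~2, the right side of \eqref{kappa} is a sum over the ramified places of numbers $e(F_v)$ that depend only on $F_v$.

Let $p_1$ be a prime that splits completely in $K=\QQ(\sqrt{-3},\sqrt[3]2,\sqrt[3]3)$. Let $\chi_1$ be a cubic character of conductor $p_1$, with field $F_1$. Let $p_2$ split completely in $KF_1(\sqrt[3]{p_1})$, and let $\chi_2$ be a cubic character of conductor $p_2$. Both characters are trivial at $2$ and $3$, and $\chi_1(p_2)=\chi_2(p_1)=1$.

For the fields of $\chi_1$, $\chi_2$ and $\chi_1\chi_2$, the right side of \eqref{kappa} therefore takes values $e_1$, $e_2$ and $e_1+e_2$. The left side is the same in all three cases, by Proposition~\ref{universal}. So it is zero.
\end{proof}

\subsection{The final formula}
Propositions~\ref{universal} and~\ref{value} complete the proof of Theorem~\ref{transversal}.

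For Theorem~\ref{main}, apply Proposition~\ref{proportional} to $Q=\delta^{n+1}u$, where $u$ has integral one on the fibers of $Y\to X$. Since $\langle\delta,\mu_\sigma\rangle=\dim\check X_\sigma$, we obtain
\[
 \frac{\wh\delta^{\,n+1}_\infty\cdot X}{\deg(\omega^n)}=h(\check X)+(n+1)\sum_{\sigma\in\Sigma}\kappa_\sigma\dim\check X_\sigma .
\]
By \eqref{euler}, it follows that for every admissible $X$, including those of type $E_7$,
\[
 h_S(X)=h(\check X)+\sum_{m,\rho}\epsilon(m,\rho)\frac{L_S'(m,\rho)}{L_S(m,\rho)}+(n+1)\sum_{\sigma\in\Sigma}\kappa_\sigma\dim\check X_\sigma .
\]
Outside type $E_7$, the last term is $-n(n+1)(\gamma+\log(2\pi))$. This proves Theorem~\ref{main}.

\end{document}
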